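\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,xspace,hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\reals}{\mathbb{R}}
\newcommand{\otilde}{\widetilde{O}}
\newcommand{\maxcut}{\textnormal{\textsc{MaxCut}}\xspace}
\newcommand{\npara}[1]{\medskip\noindent\textbf{#1}}
\newcommand{\tp}{^{\mathsf T}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\cmp}{cmp}
\DeclareMathOperator{\sdp}{sdp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\title{The Query Complexity of MAXCUT and Correlation Clustering\\ at Every Density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how much of a graph must be read to estimate its MAXCUT value, or its maximum-agreement correlation clustering value, within a factor $1\pm\eps$. A constant number of queries suffices for dense graphs, and bounded-degree graphs need $\Omega(n)$. For average degree $\Delta$ in between, Bhaskara, Daruki and Venkatasubramanian gave core-sets and streaming algorithms of size $\otilde(n/\Delta)$. However, no algorithm making $o(n)$ queries was known for $\Delta\le\sqrt n$.

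We prove that for every $\Delta$ and every small constant $\eps$, the query complexity of both problems in the general graph model is
\[ \widetilde\Theta\big(\min\{\,n/\sqrt{\Delta},\ n^2/\Delta^2\,\}\big). \]
The algorithm assumes neither regularity nor expansion, depends polynomially on $1/\eps$, and applies to all graph partition problems. It recovers a random induced subgraph in spectral norm without locating its edges, by counting collisions among walks of length one and two. It also achieves the Goemans--Williamson ratio in running time $\otilde(n/\sqrt\Delta)$. The lower bound is unconditional and holds for adaptive algorithms. Together, the two bounds also settle the complexity of two-sided testing of $k$-colorability in general graphs for every $k\ge20$.
\end{abstract}

\section{Introduction}

A sublinear algorithm may save memory, or it may avoid reading most of its input. For optimization on dense graphs, one idea provides both savings. The subgraph induced by a few random vertices has nearly the same normalized optimum as the whole graph, and it is cheap both to store and to read~\cite{GGR,FK,AVKK}. For sparse graphs neither saving is available. Estimating \maxcut accurately takes $\Omega(n)$ queries~\cite{BOT}, and $\Omega(n)$ space in one pass over a stream~\cite{KK}.

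Bhaskara, Daruki and Venkatasubramanian~\cite{BDV} asked whether $o(n)$ algorithms exist between these extremes, and answered the question for space. They showed that in a graph of average degree $\Delta$, a degree-biased sample of $\otilde(n/\Delta)$ vertices induces a \emph{core-set}: a small weighted graph with nearly the same \maxcut and correlation clustering values. Two passes over all the edges suffice to build it.

If the graph is accessed by queries, this core-set is expensive, because its edges are hard to find. A random neighbor of a sampled vertex is itself sampled with probability about $1/\Delta$, so scanning adjacency lists costs about $n$ queries. Testing all sampled pairs costs about $n^2/\Delta^2$. For $\Delta\le\sqrt n$, neither method improves on simply sampling $O(n)$ edges. It was therefore open whether moderate density helps a query algorithm at all.

We show that it does, and we determine by how much. Average degree $n^\delta$ permits $\otilde(n^{1-\delta/2})$ queries, and this is optimal until pair queries take over at $\delta=2/3$.

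\subsection{Our Results}

We work in the general graph model, which allows degree, neighbor and pair queries. Our main result is that estimating \maxcut or maximum-agreement correlation clustering within $1\pm\eps$, for constant $\eps\le1/500$, has the following complexity up to logarithmic factors.

\begin{center}
\begin{tabular}{lccc}
\hline
 & $\Delta\le n^{1/2}$ & $n^{1/2}\le\Delta\le n^{2/3}$ & $\Delta\ge n^{2/3}$\\
\hline
Upper bound from earlier methods & $n$ & $n^2/\Delta^2$ & $n^2/\Delta^2$\\
This paper, upper and lower bound & $n/\sqrt\Delta$ & $n/\sqrt\Delta$ & $n^2/\Delta^2$\\
\hline
\end{tabular}
\end{center}

Without pair queries, the complexity is $\widetilde\Theta(n/\sqrt\Delta)$ for all $\Delta$. In either model, for $\Delta=n^\delta$ with $0<\delta<1$, the number of queries needed is polynomially larger than the space used in~\cite{BDV}.

The algorithm approximates the set of all part sizes and edge densities that a partition into $k$ parts can achieve. It thus extends the estimation of graph partition problems by Goldreich, Goldwasser and Ron~\cite{GGR} to every density. One consequence is a tolerant tester for $k$-colorability with the query complexity above. We prove a matching lower bound for every $k\ge20$, even for non-tolerant testers. Whether it holds for $3\le k<20$ remains open.

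The $(1\pm\eps)$ algorithm ends with an exhaustive search taking time $\exp(\otilde(n/\Delta))$, which is essentially unavoidable under the exponential time hypothesis~\cite{FLP}. For the Goemans--Williamson ratio $0.878$, we obtain total \emph{running time} $\otilde(n/\sqrt\Delta)$. All of our algorithms estimate values; writing down a partition would already take linear time. Section~\ref{sec:overview} contains the formal statements.

\subsection{Related Work}

\npara{Dense graphs.} Approximation schemes and constant-size samples go back to~\cite{AKK,GGR,FK,AVKK}. Rudelson and Vershynin~\cite{RV} analyzed sampling through norms of random submatrices. The optimal dependence of the sample size on $\eps$ for \maxcut was found recently~\cite{BK,He,BW}.

\npara{Polynomial density.} Induced core-sets of size $\otilde(n/\Delta)$ were obtained for nearly regular graphs in~\cite{FS,BHHS} and for all graphs in~\cite{BDV}. In the general graph model, Kaufman, Krivelevich and Ron~\cite{KKR} showed that testing bipartiteness takes $\widetilde\Theta(\min\{\sqrt n,n/\Delta\})$ queries. For $k$-colorability, Ben-Eliezer, Kaufman, Krivelevich and Ron~\cite{BKKR} left a gap between $\Omega(n/\Delta)$ and $\otilde(\min\{n,n^2/\Delta^2\})$. This is the gap that we close for two-sided testers and $k\ge20$.

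\npara{Sparse graphs and lower bounds.} Bogdanov, Obata and Trevisan~\cite{BOT} proved linear query lower bounds using random linear systems, which are also the source of our hard instances. Satisfiability of a bounded-degree constraint problem is now known to be testable with $o(n)$ queries exactly when the problem has bounded width~\cite{Fei,Y2}. Random walks give sublinear testers for bipartiteness~\cite{GR,FR}, tolerant versions of them~\cite{Y1}, and \maxcut algorithms on expanders~\cite{PY}. These distinguish nearly bipartite graphs from graphs far from bipartite, and do not give approximation schemes. For streaming lower bounds see~\cite{KK,FMW}.

\npara{Correlation clustering.} The problem is due to Bansal, Blum and Chawla~\cite{BBC}. Sublinear algorithms are known for complete instances~\cite{GG,AW} and for testing perfect clusterability of bounded-degree signed graphs~\cite{AA}. We allow an arbitrary underlying graph.

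\npara{Techniques we build on.} The degree-biased core-set is from~\cite{BDV}, and sampling by degree through a uniform seed set follows~\cite{ERS}. Splitting the spectrum before sampling a submatrix appears in~\cite{BDDMR}. Approximating a zonoid by sampling is classical~\cite{BLM}. Gram matrices of walk distributions were estimated by collisions in~\cite{CKKMP,GKLMS} to study clusterable graphs. The new algorithmic step is to recover the induced subgraph of an arbitrary graph from two such matrices.

\section{Definitions}

Let $G=(V,E)$ be a simple graph with $n$ vertices, degrees $d_v$, and average degree $\Delta\ge1$. Edge weights form a symmetric matrix $A$, supported on $E$, with $|A_{uv}|\le1$. The algorithm is given $n$ and $\Delta$. It may ask for the degree of a vertex, for the $i$th neighbor of a vertex, or whether a pair of vertices is an edge. An edge is always returned with its weight. The notation $\otilde$ hides factors polynomial in $\log n$, $1/\eps$ and the number of parts $k$. Matrix norms are operator norms.

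\begin{definition}[\maxcut and correlation clustering]
For an unweighted graph, $\maxcut(G)$ is the largest number of edges crossing a bipartition. For a graph with weights $\pm1$, $CC(G)$ is the maximum, over partitions into any number of clusters, of the number of positive edges inside clusters plus the number of negative edges between clusters.
\end{definition}

Both values are at least $|E|/2=n\Delta/4$.

\begin{definition}[Profiles and core-sets]
The \emph{profile} of a partition $\sigma:V\to[k]$ consists of the numbers
\[ s_a=\frac{|\sigma^{-1}(a)|}{n},\qquad E_{ab}=\frac1{n\Delta}\sum_{\sigma(u)=a,\ \sigma(v)=b}A_{uv}\qquad(a,b\in[k]). \]
Given a symmetric $H\in\reals^{M\times M}$ and $z\in\reals^M$, the profile of $\tau:[M]\to[k]$ consists of
\[ \hat s_a=\frac1M\sum_{\tau(i)=a}z_i,\qquad \hat E_{ab}=\frac2M\sum_{\tau(i)=a,\ \tau(j)=b}H_{ij}. \]
The pair $(H,z)$ is an \emph{$(\eps,k)$-core-set} if each profile of either kind is within $\eps$, in every coordinate, of some profile of the other kind.
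\end{definition}

\section{Preliminaries}

We use three standard matrix inequalities. With $p=1$, part (b) is a scalar Bernstein bound.

\begin{theorem}[\cite{T15,T16}]\label{thm:matrix}
Let $Z_1,Z_2,\dots$ be finitely many independent random $p\times p$ matrices. In (a) and (b), assume that they are positive semidefinite, that $\|Z_i\|\le L$, and that $\|\sum_i\E Z_i\|\le\nu$.
\begin{enumerate}
\item[(a)] $\E\|\sum_iZ_i\|\le2\nu+L\ln p$.
\item[(b)] $\Pr[\|\sum_i(Z_i-\E Z_i)\|>x]\le2p\exp\big(-x^2/(2L\nu+Lx)\big)$.
\item[(c)] If instead $\E Z_i=0$, and both $\sum_i\E Z_iZ_i\tp$ and $\sum_i\E Z_i\tp Z_i$ have norm at most $\nu$, then
\[ \E\Big\|\sum_iZ_i\Big\|=O\Big(\sqrt{\nu\log 2p}+(\log 2p)\big(\E\max_i\|Z_i\|^2\big)^{1/2}\Big). \]
\end{enumerate}
\end{theorem}

We also need the vector contraction inequality.

\begin{theorem}[\cite{Maurer}]\label{thm:contraction}
Let $\phi:\reals^k\to\reals$ be $1$-Lipschitz in the Euclidean norm, and let $f_1,\dots,f_M$ be continuous maps from a compact subset of a Euclidean space to $\reals^k$. For independent uniform signs $\xi_i,\xi_{ia}$,
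\[ \E\sup_w\sum_i\xi_i\phi(f_i(w))\le\sqrt2\,\E\sup_w\sum_{i,a}\xi_{ia}f_i(w)_a. \]
\end{theorem}

\section{Technical overview}\label{sec:overview}

Fix $\eps\in(0,1)$ and $k$. Let $C_0$ be a large absolute constant; the constants in $O(\cdot)$ will not depend on it. Put
\[ D_v=d_v+\Delta,\qquad \pi(v)=\frac{D_v}{2n\Delta},\qquad \Lambda=\frac{2n}{\Delta}, \]
\[ \gamma=\frac{\eps}{C_0},\qquad\eta=\gamma^5,\qquad M=\Big\lceil\frac{C_0k\Lambda\log^3n}{\eta^2}\Big\rceil,\qquad\alpha=\frac\Lambda M. \]
Thus $\pi$ is a probability distribution, $M=\otilde(n/\Delta)$, and $1/\alpha=\otilde(1)$. If $\Delta<\alpha^{-2}$, we can afford to read the whole graph. Through the end of Section~\ref{sec:collisions} we therefore assume $\Delta\ge\alpha^{-2}$, which implies $M\le n$.

\npara{Procedure \textsc{vertex sample}.} Draw $M$ independent uniform \emph{seeds} and query their degrees. Let $c_v$ be the number of seeds adjacent to $v$, and let $\mu(v)$ be proportional to $\Delta+nc_v/M$. Output $M$ independent samples $v_1,\dots,v_M$ from $\mu$.

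We never compute the $c_v$. The distribution $\mu$ is a mixture of the uniform distribution and a random neighbor of a seed chosen in proportion to its degree. The mixing weights are determined by the seed degrees, so each sample costs $O(1)$ queries. The reweighted induced subgraph is
\[ (H_0)_{ij}=\frac{2n\Delta}{M}\cdot\frac{A_{v_iv_j}}{D_{v_i}D_{v_j}},\qquad z_i=\frac{2\Delta}{D_{v_i}}. \]

\npara{Procedure \textsc{walk sample}$(\ell)$.} For each $i$, start a Poisson number of independent walks at $v_i$, with mean $\sqrt\Delta$. A walk at $v$ dies with probability $\Delta/D_v$, and otherwise moves to a uniform neighbor. Start with $X=0\in\reals^{n\times M}$. For each walk from $v_i$ that survives $\ell$ steps and is then at $u$, add $w\sqrt{\alpha\Delta/D_u}$ to $X_{ui}$, where $w$ is the product of the weights of its edges. Output the sparse matrix $X$.

\npara{Procedure \textsc{reconstruct}.} Obtain $X,X'$ from \textsc{walk sample}$(1)$ and $X''$ from \textsc{walk sample}$(2)$, independently. Let $B_2$ be the symmetric part of $X\tp X'$, and let $B_3=X\tp X''$. Output the symmetric part $H$ of
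\[ B_3\,(B_2+\gamma^2I)^{-1}. \]

The entries of $B_2$ and $B_3$ are weighted counts of pairs of walks with a common endpoint.

\begin{theorem}[Core-set]\label{thm:coreset}
Suppose $\Delta\ge\alpha^{-2}$. With probability at least $0.9$, we have $\|H-H_0\|\le\eps$, and both $(H,z)$ and $(H_0,z)$ are $(\eps,k)$-core-sets. The first is obtained with $\otilde(n/\sqrt\Delta)$ degree and neighbor queries. The second is obtained with $\otilde(n^2/\Delta^2)$ queries if pair queries are allowed.
\end{theorem}

\begin{theorem}[Query algorithms]\label{thm:query}
For every graph, $\otilde(\min\{n/\sqrt\Delta,n^2/\Delta^2\})$ queries suffice to estimate, with probability $2/3$, either $\maxcut(G)$ or $CC(G)$ within a factor $1\pm\eps$. They also suffice to estimate, within $\pm\eps$, the fraction of edges that must be deleted to make $G$ $k$-colorable. The bound $\otilde(n/\sqrt\Delta)$ needs no pair queries.
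\end{theorem}

\begin{theorem}[Sublinear time]\label{thm:time}
In time $\otilde(n/\sqrt\Delta)$ one can compute a number that, with probability $2/3$, lies between $(\alpha_{\rm GW}-\eps)\maxcut(G)$ and $\maxcut(G)$. Here $\alpha_{\rm GW}=0.878\ldots$ is the Goemans--Williamson constant.
\end{theorem}

\begin{theorem}[Lower bound]\label{thm:lower}
There is $c>0$ such that for all large $n$ and all $1\le\Delta\le n$, the following holds for $n$-vertex graphs of a certain average degree $\Theta(\Delta)$. No algorithm that makes at most $cn/\sqrt\Delta$ queries, at most $cn^2/\Delta^2$ of them pair queries, estimates $\maxcut$ or $CC$ within a factor $1\pm1/500$ with probability $2/3$.

For each $k\ge20$, with constants depending on $k$, the same bound holds for distinguishing $k$-colorable graphs from graphs that need a constant fraction of their edges deleted to become $k$-colorable.
\end{theorem}

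\subsection{Proof of the core-set result (Theorem~\ref{thm:coreset}): an outline}

Let $D=\diag(D_v)$ and $P=D^{-1/2}AD^{-1/2}$. Let $S\in\reals^{n\times M}$ have $i$th column $e_{v_i}/\sqrt{M\pi(v_i)}$, and put $W=PS$. Then $H_0=S\tp PS$.

\npara{Longer paths are easier to find.} Finding an edge from one sampled vertex to another takes about $\Delta$ trials. A path of length two or three can be found from both ends, and by the birthday paradox about $\sqrt\Delta$ trials per vertex suffice. Section~\ref{sec:collisions} shows that this approximates $W\tp W=S\tp P^2S$ and $W\tp PW=S\tp P^3S$ in operator norm.

\npara{Dividing $P^3$ by $P^2$.} Define $R=P(P^2+\gamma^2I)^{-1}$. By the spectral theorem,
\begin{equation}\label{eq:split}
P=PRP+\gamma^2R,\qquad\|R\|\le\frac1{2\gamma}.
\end{equation}
The second term is small, and stays small after sampling. So $H_0$ is close to
\[ H_1:=W\tp RW. \]
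The sample also satisfies $WW\tp\approx P^2$. Substituting this inside $R$ expresses $H_1$ through the two matrices that we can estimate.

\npara{Preserving all partitions.} By~\eqref{eq:split}, the profile of a partition is essentially determined by the images of its parts under $P$. These images are sums of short vectors, one for each vertex. Their convex hull is preserved by sampling, by an argument that does not depend on the dimension and needs no union bound over cuts.

\section{Random induced subgraphs}\label{sec:sample}

Since $|x\tp Ax|\le\sum_vd_vx_v^2$, we have $\|P\|\le1$. Write $\psi(v)=Pe_v/\sqrt{\pi(v)}$. From $D_v\ge\max\{d_v,\Delta\}$ we get
\begin{equation}\label{eq:flat}
\|Pe_v\|^2\le\frac1\Delta,\qquad\|\psi(v)\|^2\le\Lambda,\qquad\frac{|P_{uv}|}{\sqrt{\pi(u)\pi(v)}}\le\Lambda.
\end{equation}

\begin{lemma}\label{lem:mu}
With probability $0.99$ over the seeds, $|\mu(v)/\pi(v)-1|\le\eta$ for all $v$.
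\end{lemma}
\begin{proof}
The count $c_v$ is binomial with mean $Md_v/n$, and $MD_v/n\ge2/\alpha$. So $|nc_v/M-d_v|\le\eta D_v/4$ except with probability $2\exp(-\Omega(\eta^2/\alpha))$. By a union bound, every weight $\Delta+nc_v/M$ is $(1\pm\eta/4)D_v$. Normalizing gives the claim.
\end{proof}

Fix such seeds from now on. Let $p_\ell(v,u)$ be the probability that a walk from $v$ survives $\ell$ steps and is then at $u$.

\begin{lemma}\label{lem:good}
With probability $0.99$ the sample is \emph{good}, meaning that $\|WW\tp-P^2\|\le2\eta$, and that $\sum_ip_\ell(v_i,u)\le4M\pi(u)$ for all $u\in V$ and $\ell\in\{1,2\}$. A good sample has $\|W\|\le2$.
\end{lemma}
\begin{proof}
The matrix $WW\tp=\frac1M\sum_i\psi(v_i)\psi(v_i)\tp$ is a sum of independent positive semidefinite terms of norm at most $\alpha$. Its mean $P\diag(\mu/\pi)P$ is within $\eta$ of $P^2$. By Theorem~\ref{thm:matrix}(b), it is within $\eta$ of its mean except with probability $2n\exp(-\Omega(\eta^2/\alpha))$.

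Next, $p_1(v,u)=\mathbf 1_{uv\in E}/D_v$. Hence $p_\ell(v,u)\le1/\Delta$ and $\sum_v\pi(v)p_\ell(v,u)\le\pi(u)$ for $\ell=1,2$. The sum in the statement therefore has terms at most $1/\Delta$ and mean at most $2M\pi(u)$. As $M\pi(u)\Delta\ge1/\alpha$, it exceeds $4M\pi(u)$ with probability at most $2\exp(-\Omega(1/\alpha))$. A union bound finishes the proof.
\end{proof}

\subsection{Removing the small eigenvalues}

\begin{lemma}\label{lem:tail}
$\E\|H_0-H_1\|=O(\gamma)$.
\end{lemma}
\begin{proof}
Put $K=\gamma^2R=P-PRP$, so that $H_0-H_1=S\tp KS$. We have $\|K\|\le\gamma/2$ and $K^2\preceq P^2$. Write $\chi_v=e_v/\sqrt{M\pi(v)}$. By~\eqref{eq:split} and~\eqref{eq:flat},
\[ \|K\chi_v\|^2\le\alpha,\qquad|\chi_u\tp K\chi_v|\le\alpha+\frac{\alpha}{2\gamma}\le\frac\alpha\gamma,\qquad M\,\E_{v\sim\mu}\,\chi_v\chi_v\tp\preceq2I. \]
In particular, the diagonal part of $S\tp KS$ has norm at most $\alpha/\gamma\le\gamma$.

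For a uniform subset $J\subseteq[M]$, the off-diagonal part equals four times the expectation of the $J\times([M]\setminus J)$ block, padded with zeros. For fixed $J$, the rows and columns of this block use independent samples. So the off-diagonal part has expected norm at most $4\E\|S\tp KS'\|$, where $S'$ is an independent copy of $S$.

We apply Theorem~\ref{thm:matrix}(a) three times. Applied to $\sum_iK\chi_{v_i}\chi_{v_i}\tp K$, it gives $\E\|KS\|^2\le\gamma^2+\alpha\ln n$. Next let $L(S)=\max_v\|S\tp K\chi_v\|^2$. Applied to the diagonal matrices with entries $(\chi_{v_i}\tp K\chi_v)^2$, $v\in V$, it gives
\[ \E L(S)\le4\alpha+(\alpha/\gamma)^2\ln n\le5\alpha. \]
Finally, applied to the columns of $S\tp KS'$ with $S$ fixed, it gives
\[ \E\|S\tp KS'\|^2\le4\,\E\|KS\|^2+\E L(S)\ln M=O(\gamma^2).\qedhere \]
\end{proof}

\subsection{Preserving the profiles}

\begin{lemma}\label{lem:profiles}
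With probability $0.99$, $(H_1,z)$ is an $(O(\gamma),k)$-core-set.
\end{lemma}
\begin{proof}
Let $\Psi(v)=(\psi(v),\,2\Delta/D_v)\in\reals^{n+1}$, so $\|\Psi(v)\|^2\le\Lambda+4\le3\Lambda$. A fractional partition assigns a probability vector in $\reals^k$ to each element. For fractional partitions $f$ of $V$ and $\hat f$ of $[M]$, define
\[ F(f)=\Big(\sum_v\pi(v)f_a(v)\Psi(v)\Big)_{a\in[k]},\qquad \hat F(\hat f)=\Big(\frac1M\sum_i\hat f_a(i)\Psi(v_i)\Big)_{a\in[k]}. \]

\npara{The two images are close.} The images of $F$ and $\hat F$ are compact and convex. For $w=(w_1,\dots,w_k)$ let $g_w(v)=\max_a\langle w_a,\Psi(v)\rangle$. The support functions of the images are $\E_\pi g_w$ and $\frac1M\sum_ig_w(v_i)$. Their Euclidean Hausdorff distance is therefore
\[ \sup_{\|w\|\le1}\Big|\E_\pi g_w-\frac1M\sum_ig_w(v_i)\Big|. \]
Since $\E_\pi\psi\psi\tp=P^2\preceq I$, we have $\E_\pi g_w^2\le\sum_a\E_\pi\langle w_a,\Psi\rangle^2\le5$. Replacing $\pi$ by $\mu$ thus changes the supremum by at most $\sqrt5\,\eta$. After this replacement, bound the deviation in each direction by symmetrization and Theorem~\ref{thm:contraction}, with $\phi=\max$. The expected supremum is at most
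\[ \frac{4\sqrt2}M\,\E\Big\|\Big(\sum_i\xi_{ia}\Psi(v_i)\Big)_{a\in[k]}\Big\|\le\frac{4\sqrt2}{M}\sqrt{3kM\Lambda}=O(\sqrt{k\alpha})=O(\eta). \]
By Markov's inequality, the Hausdorff distance is $O(\eta)$ with probability $0.99$.

\npara{Rounding.} Round a fractional partition independently at each element. The expected squared change in $F$ is at most
\[ \sum_v\pi(v)^2\|\Psi(v)\|^2=\sum_v\Big(\pi(v)\|Pe_v\|^2+\frac1{n^2}\Big)\le\frac2\Delta. \]
For $\hat F$ it is at most $3\alpha$. Both bounds are $O(\eta^2)$. So for every partition $\sigma$ of $V$ there is a partition $\tau$ of $[M]$ with $\|F(\sigma)-\hat F(\tau)\|=O(\eta)$, and conversely.

\npara{Comparing profiles.} For such a pair, put $x_a(v)=\sqrt{\pi(v)}\,\mathbf 1_{\sigma(v)=a}$ and $y_a(i)=\mathbf 1_{\tau(i)=a}/\sqrt M$. These vectors have norm at most $1$, and
\[ F(\sigma)_a=(Px_a,s_a),\qquad\hat F(\tau)_a=(Wy_a,\hat s_a). \]
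Hence $|s_a-\hat s_a|=O(\eta)$ and $\|Px_a-Wy_a\|=O(\eta)$. By~\eqref{eq:split},
\[ E_{ab}=2x_a\tp Px_b=2(Px_a)\tp R(Px_b)\pm\gamma=2(Wy_a)\tp R(Wy_b)\pm O(\gamma+\eta/\gamma)=\hat E_{ab}\pm O(\gamma).\qedhere \]
\end{proof}

\section{Reconstruction via collisions}\label{sec:collisions}

A single output of \textsc{walk sample} is usually far from its mean, since it has only about $\sqrt\Delta$ nonzero entries per column. The product of two independent outputs is nevertheless concentrated.

\begin{lemma}\label{lem:collision}
Fix a good sample and $\ell\in\{1,2\}$. Let $X$ and $Y$ be independent outputs of \textnormal{\textsc{walk sample}}$(1)$ and \textnormal{\textsc{walk sample}}$(\ell)$. Then $\E\|X\tp Y-W\tp P^{\ell-1}W\|=O(\eta)$.
\end{lemma}
\begin{proof}
We first collect facts about $Y$; they hold for $X$ as well. Since $P^\ell=D^{-1/2}(AD^{-1})^\ell D^{1/2}$ and $\alpha\Delta^2=2n\Delta/M$,
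\[ \E Y_{ui}=\sqrt\Delta\,\sqrt{\alpha\Delta/D_u}\,\big((AD^{-1})^\ell\big)_{uv_i}=(P^\ell S)_{ui}. \]
So $\E Y=P^{\ell-1}W$. By Poisson splitting, all entries of $Y$ are independent.

Let $\nu_{ui}$ count the walks contributing to $Y_{ui}$. It is Poisson with mean $\sqrt\Delta\,p_\ell(v_i,u)\le1$. Put $\omega_u=\alpha\Delta/D_u\le\alpha$, and let $Y_u$ be row $u$ of $Y$. Then $\|Y_u\|^2\le\omega_u\sum_i\nu_{ui}^2$. Because the sample is good, $\omega_u\sum_i\E\nu_{ui}\le4/\sqrt\Delta$. As $\E\nu_{ui}^2\le2\E\nu_{ui}$, it follows that
\begin{equation}\label{eq:row}
\E\|Y_u\|^2\le8/\sqrt\Delta.
\end{equation}
The variances of the entries of column $i$ sum to at most $\sum_u\omega_u\E\nu_{ui}\le\alpha\sqrt\Delta$. Hence
\begin{equation}\label{eq:col}
\|\E Y\tp Y\|\le\|\E Y\|^2+\alpha\sqrt\Delta\le4+\alpha\sqrt\Delta.
\end{equation}
A Poisson variable exceeds twice its mean by $x$ with probability $e^{-\Omega(x)}$. Therefore $\max_{u,i}\nu_{ui}$ has $L^2$ norm $O(\log n)$, and $\max_u\omega_u\sum_i\nu_{ui}$ has $L^2$ norm $O(1/\sqrt\Delta+\alpha\log n)=O(\alpha\log n)$. By Cauchy--Schwarz,
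\begin{equation}\label{eq:max}
\E\max_u\|Y_u\|^2=O(\alpha\log^2n).
\end{equation}

Now decompose the product according to where the walks meet: $X\tp Y=\sum_uX_u\tp Y_u$. The centered terms $Z_u=X_u\tp Y_u-\E X_u\tp Y_u$ are independent. By~\eqref{eq:row} and~\eqref{eq:col},
\[ \sum_u\E Z_uZ_u\tp\preceq\sum_u\E\|Y_u\|^2\cdot\E X_u\tp X_u\preceq\frac8{\sqrt\Delta}\,\E X\tp X\preceq40\alpha I. \]
The same bound holds for $\sum_u\E Z_u\tp Z_u$. By~\eqref{eq:max} and the independence of $X$ and $Y$, we have $\E\max_u\|Z_u\|^2=O(\alpha^2\log^4n)$. Theorem~\ref{thm:matrix}(c) bounds the expected error by $O(\sqrt{\alpha\log n}+\alpha\log^3n)=O(\eta)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:coreset}]
Apply Lemmas~\ref{lem:mu}--\ref{lem:profiles} and~\ref{lem:collision}, with Markov's inequality where needed. With probability at least $0.94$, the sample is good, $(H_1,z)$ is an $(O(\gamma),k)$-core-set, and
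\[ \|H_0-H_1\|=O(\gamma),\qquad\|B_2-W\tp W\|=O(\eta),\qquad\|B_3-W\tp PW\|=O(\eta). \]
In particular $B_2+\gamma^2I\succeq\frac12\gamma^2I$. If $U,U'\succeq\frac12\gamma^2I$, then $\|U^{-1}-(U')^{-1}\|\le4\gamma^{-4}\|U-U'\|$. So each $\approx$ below hides an error of norm $O(\eta/\gamma^4)=O(\gamma)$:
\begin{align*}
H_1=W\tp P(P^2+\gamma^2I)^{-1}W&\approx W\tp P(WW\tp+\gamma^2I)^{-1}W\\
&=W\tp PW\,(W\tp W+\gamma^2I)^{-1}\approx B_3(B_2+\gamma^2I)^{-1}.
\end{align*}
Since $H_1$ is symmetric, $\|H-H_1\|=O(\gamma)$. Changing a matrix by $O(\gamma)$ in norm changes each $\hat E_{ab}$ by $O(\gamma)$. For large $C_0$, all the resulting errors are at most $\eps$.

Sampling the vertices takes $O(M)$ queries, and reading $H_0$ takes at most $M^2$ more. \textsc{Reconstruct} makes $O(M\sqrt\Delta)$ queries in expectation. We abort it if it exceeds $100$ times this bound.
\end{proof}

\section{Algorithms for MAXCUT}

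For $k=2$ we have $\maxcut(G)=n\Delta\max_\sigma E_{12}\ge n\Delta/4$. Maximizing $\hat E_{12}$ over the cheaper of the two core-sets gives a $(1\pm4\eps)$-approximation. If $\Delta<\alpha^{-2}$ we read the graph instead. This proves Theorem~\ref{thm:query} for \maxcut.

To obtain sublinear time, we solve a semidefinite program without writing down $H$. The following is a routine use of the matrix multiplicative weights method of Arora and Kale~\cite{AK}.

\begin{lemma}\label{lem:sdp}
Let $C\in\reals^{M\times M}$ be symmetric with $\|C\|\le b$, where $b\ge1$. Let $\sdp(C)$ be the maximum of $\langle C,Z\rangle$ over $Z\succeq0$ with all $Z_{ii}=1/M$. With probability $0.99$, one can estimate $\sdp(C)$ within $O(\gamma)$ using $\mathrm{poly}(b/\gamma,\log M)$ products of $C$ with a vector and $M\cdot\mathrm{poly}(b/\gamma,\log M)$ further time.
\end{lemma}
\begin{proof}
For $Z\succeq0$ of trace $1$, let $\delta(Z)=\sum_i|Z_{ii}-1/M|$. Rescaling its Gram vectors to length $M^{-1/2}$ moves them by total squared distance at most $\delta(Z)$. With $\lambda=b^2/\gamma$, this gives
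\[ \langle C,Z\rangle\le\sdp(C)+2b\sqrt{\delta(Z)}\le\sdp(C)+\gamma+\lambda\delta(Z). \]
In round $j$, let $Z_j=U_j^2/\tr U_j^2$, where $U_j=\exp(\frac\theta2\sum_{r<j}C_r)$. Estimate the diagonal of $Z_j$ to $\ell_1$ error $\gamma/\lambda$. Let $y_i$ be the sign of the estimate of $(Z_j)_{ii}-1/M$, and put
\[ C_j=C-\lambda\diag(y)+\frac\lambda M\Big(\sum_iy_i\Big)I. \]
Then $\langle C_j,Z_j\rangle\le\sdp(C)+3\gamma$, whereas $\langle C_j,Z^*\rangle=\sdp(C)$ for an optimal $Z^*$. Also $\|C_j\|\le3\lambda$. Take $\theta=\gamma/(3\lambda)^2$ and $\lceil(3\lambda/\gamma)^2\ln M\rceil$ rounds. The regret bound of~\cite{AK} says that the average of $\langle C_j,Z_j\rangle$ is at least the average of $\langle C_j,Z^*\rangle$ minus $O(\gamma)$. So the first average is $\sdp(C)\pm O(\gamma)$, and we output an estimate of it.

For a standard Gaussian vector $\zeta$, the quantities $(U_j\zeta)_i^2$ and $\zeta\tp U_jC_jU_j\zeta$ have means $(U_j^2)_{ii}$ and $\langle C_j,U_j^2\rangle$. Their standard deviations are $O((U_j^2)_{ii})$ and $O(\lambda\tr U_j^2)$. Medians of means therefore supply all the estimates. The exponent in $U_j$ has norm $\mathrm{poly}(b/\gamma,\log M)$, so a Taylor polynomial of such degree computes $U_j\zeta$ to sufficient accuracy.
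\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:time}]
If $\Delta<\alpha^{-2}$, read the graph and solve its Goemans--Williamson relaxation in nearly linear time~\cite{AK,LP}. Otherwise, note that $H_0$ is nonnegative with zero diagonal. The relaxation of $\max_\tau\hat E_{12}$ for $H_0$ has value
\[ \Phi(H_0)=\tfrac12\big(\mathbf 1\tp H_0\mathbf 1/M+\sdp(-H_0)\big), \]
and $\alpha_{\rm GW}\Phi(H_0)\le\max_\tau\hat E_{12}\le\Phi(H_0)$ by~\cite{GW}. The function $\Phi$ is $1$-Lipschitz in operator norm, so it suffices to estimate $\Phi(H)$.

Products with $B_2$, $B_3$ and $B_3\tp$ take time $\otilde(n/\sqrt\Delta)$, using their sparse factors. The spectrum of $B_2+\gamma^2I$ lies in $[\gamma^2/2,5]$. Replacing its inverse by $O(\gamma^{-2}\log(1/\gamma))$ terms of a Neumann series changes $H$ by at most $\gamma$. Lemma~\ref{lem:sdp}, with $b=O(\gamma^{-2})$, now gives $\widetilde\Phi=\Phi(H_0)\pm O(\eps)$ in time $\otilde(n/\sqrt\Delta)$. Output $\alpha_{\rm GW}\,n\Delta\,(\widetilde\Phi-C_1\eps)$ for a suitable constant $C_1$, and rescale $\eps$.
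\end{proof}

\section{A matching lower bound}\label{sec:lower}

We encode a system of parity equations on about $N=n/\Delta$ variables. A variable is represented by clouds of about $\Delta$ vertices, and an equation by a constant number of vertices. An algorithm can visit each variable many times, but it seldom learns that two visits reached the same variable. With $Q$ queries it detects only about $Q^2/n+Q/N$ such coincidences. We will see that it needs $\Omega(N)$ of them.

\subsection{The hard instances}

Let $t\ge100$, $T=512t$ and $N\ge4$. There are ten \emph{groups} of $N$ variables each. There are $t$ \emph{equation layers} and, for each group, $T$ \emph{cloud layers}. Each layer contains $N$ \emph{items}. An item of an equation layer is called an \emph{equation} and has ten \emph{slots}, one for each group. An item of a cloud layer has one slot, belonging to the group of that layer.

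For each layer and each group occurring in it, choose an independent uniform bijection from its $N$ slots to the variables of the group. Write $\var(h)$ for the variable of slot $h$. Each slot also has a sign $g(h)$. An equation $e$ with slots $h_1,\dots,h_{10}$ and variables $x_j=\var(h_j)$ imposes on an assignment $\sigma$ of signs the condition
\[ \prod_j\sigma(x_j)=b_e,\qquad\text{where }b_e=\prod_jg(h_j). \]
In the \textsc{no} distribution, the signs $g(h)$ are independent and uniform. In the \textsc{yes} distribution, they are conditioned on $b_e=1$ for all $e$, so $\sigma\equiv1$ is a solution. In the \textsc{no} distribution, every assignment violates at least a quarter of the $Nt$ equations, except with probability $2^{10N}e^{-Nt/8}<0.01$.

\npara{The graph.} A cloud item with slot $h$ contributes two vertices, with \emph{tags} $s\in\{+,-\}$. The vertex tagged $s$ belongs to the cloud $K(\var(h),s\,g(h))$. Each cloud thus has $T$ vertices. Join $K(x,+)$ completely to $K(x,-)$. An equation contributes $512$ vertices, tagged by the $s\in\{\pm\}^{10}$ with $\prod_js_j=1$. Join the vertex tagged $s$ to all of $K(x_j,s_jg(h_j))$, for each $j$. The graph is simple, it has $\Theta(Nt)$ vertices, and all degrees are $\Theta(t)$.

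\begin{lemma}\label{lem:gap}
If the best assignment satisfies a fraction $\varphi$ of the equations, then $\maxcut=(8240+140\varphi)NtT$.
\end{lemma}
\begin{proof}
The vertices of a cloud are nonadjacent and have the same neighbors. So some maximum cut splits no cloud. This cut separates $K(x,+)$ from $K(x,-)$: otherwise, moving one of them gains $T^2$ edges and loses at most $256tT=T^2/2$. Hence $K(x,s)$ lies on side $s\sigma(x)$ for some assignment $\sigma$.

An equation vertex whose ten clouds lie on sides $y_1,\dots,y_{10}$ contributes $T(10+|\sum_jy_j|)/2$ when placed optimally. Over the vertices of $e$, the vector $y$ ranges over all vectors with product $+1$ if $\sigma$ satisfies $e$, and with product $-1$ otherwise. In the two cases, the sum of $|\sum_jy_j|$ is
\[ 2(1\cdot10+45\cdot6+210\cdot2)=1400\qquad\text{and}\qquad2(10\cdot8+120\cdot4)=1120. \]
So $e$ contributes $3260T$ if satisfied and $3120T$ if not. The pairs of clouds contribute $10NT^2=5120NtT$.
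\end{proof}

The \textsc{yes} value is therefore $8380NtT$, and the \textsc{no} value is at most $8345NtT$ with probability $0.99$. A $(1\pm1/500)$-approximation tells them apart.

\subsection{Simulating the queries}

For slots $h,h'$ of the same group, define the \emph{comparison} $\cmp(h,h')$ to be $g(h)g(h')$ if $\var(h)=\var(h')$, and $0$ otherwise. It \emph{succeeds} if it is nonzero. The rest of this section uses only the following properties of the graph.
\begin{enumerate}
\item[(P1)] Each item contributes $\Theta(1)$ tagged vertices. Adjacency of two vertices is determined by their layers, their tags, and at most one comparison between slots of their items.
\item[(P2)] The neighbors of a vertex $u$ are indexed by triples $(h,\ell,r)$, where $h$ is a slot of its item, $\ell$ is a layer, and $r$ is a rank. The set of triples does not depend on $\var$ or $g$. It has $\Theta(t)$ elements, of which $O(1)$ involve any one layer. The neighbor $(h,\ell,r)$ lies in the item of $\ell$ that has a slot $h'$ with $\var(h')=\var(h)$. Its tag is determined by $u$, the triple, and $\cmp(h,h')$.
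\end{enumerate}

Name the vertices by a uniformly random permutation, and order the triples of each vertex uniformly and independently. Consider an algorithm that makes $Q\le cN\sqrt t$ distinct queries, at most $cN^2$ of them pair queries. We answer them with a simulator that knows the names and orders, but not $\var$ or $g$. It maintains a set of \emph{open} items.

When the algorithm uses a name that has not appeared before, the simulator opens the item of that vertex. Degree queries need nothing more, and a pair query needs at most one comparison. For a neighbor query with triple $(h,\ell,r)$, the simulator compares $h$ with the corresponding slot of each open item of layer $\ell$. If no comparison succeeds, it is told which item contains the required slot $h'$, together with $\cmp(h,h')$. It opens that item, and we say that $h'$ is \emph{inherited} from $h$. In either case it can answer the query.

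Let $B$ be the number of comparisons made, plus ten times the number of pairs of open items lying in a common layer. Inheritances are not counted as comparisons.

\begin{lemma}\label{lem:budget}
$\E B=O(cN^2)$ for small $c$.
\end{lemma}
\begin{proof}
A \emph{request} to layer $\ell$ is a new name used by the algorithm whose vertex lies in $\ell$, or a neighbor query whose triple involves $\ell$. There are at most $2Q$ requests. Apart from pair queries, $B$ is at most $11$ times the number of pairs of requests to a common layer.

Call a neighbor query \emph{late} if half of the list has already been read. Only $O(Q/t)$ lists get that far, so each layer receives $O(Q/t)$ late requests. Fewer than half of the names ever appear. Hence every other request goes to a given layer with probability $O(1/t)$, conditioned on the past. Each of the $O(t)$ layers thus receives $O(Q^2/t^2)$ pairs of requests in expectation, and $\E B\le cN^2+O(Q^2/t)$.
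\end{proof}

Put $\rho=2^{-13}$ and $\beta=\rho/1200$. Abort the simulation just before $B$ would exceed $\beta N^2$. For small $c$, this happens with probability at most $0.01$. Fix the names, the orders and the algorithm's coins, so that the simulator is deterministic.

\subsection{Indistinguishability}

Each slot of an open item that is not inherited starts a new \emph{handle}, which is \emph{born} in that item. An inherited slot joins the handle of the slot from which it is inherited. All slots of a handle have the same variable, called its \emph{value}. We record a \emph{disequality} between two handles for each failed comparison, and for each pair of open slots with the same layer and group. There are at most $B$ disequalities.

To control the conditional distribution, we give the simulator extra information by \emph{exposing} the values of some handles:
\begin{itemize}
\item When a comparison between different handles succeeds, both are exposed as part of the answer.
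\item When a handle reaches $N/4$ disequalities, it is exposed.
\item Whenever a handle is exposed, the other handles born in the same item are then exposed one at a time. That item is also called exposed.
\end{itemize}
A comparison, or the opening of an item, adds at most $N/4$ disequalities to any handle, because $B\le\beta N^2$. So an unexposed handle never has more than $N/2$. The \emph{transcript} consists of everything the simulator is told.

\begin{lemma}\label{lem:uniform}
In the \textnormal{\textsc{no}} distribution, condition on the transcript so far and on the values of all handles but one unexposed handle. That handle takes any given value with probability at most $2/N$.
\end{lemma}
\begin{proof}
A transcript imposes conditions on $\var$ and separate conditions on $g$, and these two are independent. The conditions on $\var$ say that it is constant on handles, takes the exposed values, and obeys the disequalities. Every valuation of the handles meeting these conditions extends to the same number of bijections. So the conditional distribution is uniform on such valuations. Once the other values are fixed, at least $N/2$ choices remain.
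\end{proof}

\begin{lemma}\label{lem:expand}
In the \textnormal{\textsc{no}} distribution, with probability $0.98$, every set of $r\ge1$ exposed equations involves more than $6r$ variables.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:uniform}, a comparison between different handles, not both exposed, succeeds with probability at most $2/N$. Such successes expose at most $4\beta N$ items in expectation. At most $8\beta N$ handles reach $N/4$ disequalities. By Markov's inequality, at most $\rho N$ items are exposed, with probability $0.99$.

At least nine handles are born in an open equation. They belong to different groups, so only one of them takes part in the event that causes its exposure. The next eight are exposed one at a time, and Lemma~\ref{lem:uniform} applies to each.

Number the exposed equations in order, and fix $r$ indices not exceeding $\rho N$. Each of the corresponding $8r$ values repeats an earlier one of them with conditional probability at most $16r/N$. If these equations involve at most $6r$ variables, there are at least $2r$ repeats. The probability that this happens for some set of indices is at most
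\[ \sum_{1\le r\le\rho N}\Big(\frac{e\rho N}r\Big)^r2^{8r}\Big(\frac{16r}N\Big)^{2r}\le\sum_{r\ge1}(2^{18}\rho^2)^r<0.01.\qedhere \]
\end{proof}

Link two slots if one is inherited from the other, or if they were compared successfully. Call the connected components \emph{classes}; slots of unopened items are singletons. A transcript is \emph{safe} if, for every nonempty set $F$ of equations, some class contains an odd number of the slots of $F$.

\begin{lemma}\label{lem:safe}
A transcript satisfying the conclusion of Lemma~\ref{lem:expand} is safe. A safe transcript has the same probability in the two distributions.
\end{lemma}
\begin{proof}
Suppose that $F\ne\emptyset$ meets every class evenly. Then all its equations are open, and they involve at most $5|F|$ variables. Consider an unexposed equation of $F$. Each of the at least nine handles born in it is a whole class. It must therefore contain another slot of $F$, and that slot is inherited. An equation has at most one inherited slot, so at most $|F|/9$ equations of $F$ are unexposed. The others involve more than $6\cdot\frac89|F|>5|F|$ variables, a contradiction.

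For the second claim, fix $\var$ consistent with the transcript; $\var$ has the same distribution in both cases. The transcript then occurs exactly when $g(h)g(h')$ takes a prescribed value on every link. The density of the \textsc{yes} signs with respect to the \textsc{no} signs is
\[ \prod_e(1+b_e)=\sum_F\prod_{e\in F}b_e. \]
For $F\ne\emptyset$, flip all signs in a class that $F$ meets oddly. This preserves the event and negates $\prod_{e\in F}b_e$. So only $F=\emptyset$ contributes to the probability of the event.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower} for \maxcut]
Average over the names, orders and coins. In the \textsc{no} distribution, the simulation finishes with a safe transcript with probability at least $0.97$. By Lemma~\ref{lem:safe}, the algorithm's outputs in the two distributions are within total variation distance $0.03$. By Lemma~\ref{lem:gap}, a correct algorithm would make this distance at least $1/3-0.01$.

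Given $n$ and $\Delta$, take $t=\max\{100,\lfloor c_1\Delta\rfloor\}$ for a small constant $c_1$. Take the largest $N$ for which the graph has at most $n$ vertices, and pad with isolated vertices having fixed names. Then $N\ge4$, the average degree is $\Theta(\Delta)$, $N\sqrt t=\Theta(n/\sqrt\Delta)$, and $N^2=\Theta(n^2/\Delta^2)$.
\end{proof}

\section{Correlation Clustering and Coloring}

We now prove the remaining parts of Theorems~\ref{thm:query} and~\ref{thm:lower}.

\subsection{Correlation clustering}

\npara{Upper bound.} As in~\cite{BDV}, we first bound the number of clusters. Assigning each cluster to one of $k$ parts at random preserves all positive agreements, and loses each negative agreement with probability $1/k$. So $k=\lceil1/\eps\rceil$ clusters achieve $(1-\eps)CC(G)$. The number of agreements of a $k$-partition is
\[ \frac{n\Delta}4\Big(1+\sum_aE_{aa}-\sum_{a\ne b}E_{ab}\Big). \]
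An $(\eps/k^2,k)$-core-set therefore gives a $(1\pm O(\eps))$-approximation.

\npara{Lower bound.} In the graph of Section~\ref{sec:lower}, make the edges between clouds negative and all other edges positive. The signs depend only on layers, so the simulation is unchanged. It suffices to prove the following.

\begin{lemma}
This signed graph has $CC=(8240+140\varphi)NtT$, with $\varphi$ as in Lemma~\ref{lem:gap}.
\end{lemma}
\begin{proof}
Two clusters achieve this value, by the computation in Lemma~\ref{lem:gap}. Conversely, as in that proof, some optimal clustering splits no cloud and separates the two clouds of each variable. Order the clusters, and set $\sigma(x)=+1$ exactly when the cluster of $K(x,+)$ precedes that of $K(x,-)$.

Fix an equation. Let $n_a\le10$ be the number of its variables that have a cloud in cluster $a$, so $\sum_an_a=20$. Let $m_a(s)$ be the number of clouds in cluster $a$ adjacent to the vertex tagged $s$. The equation contributes at most
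\[ T\sum_s\max_am_a(s)\le T\Big(2560+\sum_aJ_a\Big),\qquad J_a=\sum_s\max\{0,m_a(s)-5\}. \]
Any nine coordinates of a random tag are independent and uniform. Hence $J_a=0$ for $n_a\le5$, and $J_a=8,36,94,187$ for $n_a=6,7,8,9$. In all these cases $J_a\le21n_a$. If $n_a=10$, then $J_a$ is $1400/4=350$ or $1120/4=280$, depending on a parity.

If at most one cluster has $n_a=10$, then $\sum_aJ_a\le350+210=560$. If two do, the sum is $700$ when $\sigma$ satisfies the equation and $560$ otherwise. So a satisfied equation contributes at most $3260T$ and a violated one at most $3120T$.
\end{proof}

\subsection{Testing $k$-colorability}

\npara{Upper bound.} The fraction of edges that must be deleted is $\min_\sigma\sum_aE_{aa}$, so an $(\eps/k,k)$-core-set suffices.

\npara{Lower bound.} Fix $k\ge20$. We build a different graph on the same items. A variable $x$ of group $j$ now has $k$ clouds, completely joined to one another: the two clouds $K(x,\pm)$, and a cloud $K(x,a)$ for each \emph{name} $a\in[k]\setminus\{2j-1,2j\}$. Each cloud item of $x$ contributes its two signed vertices as before, and a vertex tagged $a$ to each $K(x,a)$. An equation contributes two kinds of vertices.
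\begin{itemize}
\item For each name $a$ and each two groups $j,j'$ that use it, a \emph{tie} vertex. It is adjacent to all clouds of $x_j$ and $x_{j'}$ except those named $a$.
\item For each $s$ with $\prod_js_j=-1$, a \emph{clause} vertex. It is adjacent to each $K(x_j,s_jg(h_j))$, and to each cloud $K(x_j,a)$ with $a$ even or $a>20$.
\end{itemize}
Properties (P1) and (P2) hold, so the two distributions are indistinguishable as before. It remains to check the gap.

In the \textsc{yes} case, give $K(x,a)$ color $a$. For $x$ in group $j$, give $K(x,+)$ color $2j-1$ and $K(x,-)$ color $2j$. A tie vertex takes the color of its name. A clause vertex has $s_jg(h_j)=-1$ for some $j$, and takes color $2j-1$. This coloring is proper.

In the \textsc{no} case, take a coloring with the fewest monochromatic edges in which each cloud has one color. Call an equation $e$ \emph{clean} if no monochromatic edge touches its vertices or joins two clouds of one of its variables. For a clean $e$, the tie vertices force all its clouds named $a$ to share a color $\kappa(a)$. Any two names occur together in some group, so $\kappa$ is a permutation. The signed clouds of $x_j$ thus have colors $\kappa(2j-1)$ and $\kappa(2j)$. Let $K(x_j,u_j)$ be the one colored $\kappa(2j-1)$. Then $\prod_ju_j=b_e$, since otherwise some clause vertex sees all $k$ colors.

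For distinct colors, let $[p<p']$ be $+1$ if $p<p'$ and $-1$ otherwise. Then
\[ u_j=\big[\text{color of }K(x_j,+)<\text{color of }K(x_j,-)\big]\cdot\big[\kappa(2j-1)<\kappa(2j)\big]. \]
The first factor depends only on the clouds of $x_j$. The second can be read from the clouds of $x_{j+1}$, with indices modulo $10$. Let $\sigma(x)$ be the product of the two factors read from $x$, with ties broken arbitrarily. This assignment does not depend on $e$, and it satisfies every clean equation.

So with probability $0.99$, at least $Nt/4$ equations are not clean. Each of them has $T$ monochromatic edges at one of its own vertices, or a variable with $T^2\ge tT$ monochromatic edges between its clouds. A variable lies in $t$ equations. Hence at least $NtT/4$ edges are monochromatic, out of $O_k(Nt^2)$ in all. This completes the proof of Theorem~\ref{thm:lower}.

\end{document}
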